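\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\one{{\mathbf 1}}

\begin{document}

\title[Growth rates of right-angled Artin groups]{On the arithmetic nature of the growth rates of right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the right-angled Artin group $(F_2\times\Z)*F_4$ has transcendental growth rate with respect to an explicit generating set, and that the same happens for the fundamental group of a closed $3$-manifold. For a second right-angled Artin group, the growth rates generate a field of infinite transcendence degree, and no algorithm can tell which of them are algebraic. These results rest on an exact formula for certain growth series of free products.
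\end{abstract}

\subjclass[2020]{20F65, 20F36, 11J89, 20F10}

\maketitle

\section{Introduction and results}

A classical problem in geometric group theory, discussed by Grigorchuk and de la Harpe \cite{GH}, is to understand which real numbers are growth rates of groups. Its most basic arithmetic instance asks when a growth rate can be transcendental. Our aim is to show that this happens for some of the simplest finitely presented groups.

We write $F_n$ for the free group of rank $n$. If $X$ is a subset of a group, then $|g|_X$ is the length of a shortest word over $X\cup X^{-1}$ representing $g$, and $|g|_X=\infty$ if there is no such word.

\begin{definition}
Let $G$ be an infinite group generated by a finite set $X$, and let $s_m$ be the number of elements $g$ with $|g|_X=m$. The growth series and the growth rate of $(G,X)$ are
$$
f_{G,X}(t)=\sum_{m\ge0}s_mt^m,\qquad \omega(G,X)=\lim_{m\to\infty}s_m^{1/m}.
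$$
\end{definition}

The radius of convergence of $f_{G,X}$ is $1/\omega(G,X)$. Hence the growth rate is algebraic whenever the growth series is rational, algebraic, or D-finite. The series is rational for every generating set if $G$ is hyperbolic \cite{Can,Gro}, virtually abelian \cite{Ben}, or the integer Heisenberg group \cite{DS}. It is also rational for the standard generators of a right-angled Artin group \cite{Chi}. Stoll \cite{Sto} found transcendental growth series in higher Heisenberg groups, but there the growth rate is $1$.

Transcendental growth rates are known to exist for two indirect reasons. Erschler \cite{Ers} showed that there are uncountably many growth rates, which gives no information on finitely presented groups. Bodart \cite{Bod} used the unsolvability of the word problem to obtain a finitely presented group with transcendental spectral radius. Combined with the growth tightness of free products \cite{Sam}, his argument also yields finitely presented groups whose growth rate is not computable. It cannot apply to a group with solvable word problem. As far as we know, it has remained open whether a finitely presented group with solvable word problem can have a transcendental growth rate, and in particular whether an automatic group, a CAT(0) group or a $3$-manifold group can. Our first result answers all of these questions.

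\begin{theorem}\label{T1}
Let
$$
G_1=\langle a,b,z,x_1,x_2,x_3,y\mid az=za,\ bz=zb\rangle\cong(F_2\times\Z)*F_4,
$$
and let $X$ consist of the nineteen elements
$$
\begin{gathered}
z,\ \ a,\ \ az,\ \ az^{-1},\ \ b,\ \ bz,\ \ bz^{-1},\qquad x_i,\ \ x_i^{-1}y\quad(i=1,2,3),\\
x_1^{-1}ax_1,\ \ x_1^{-1}bx_1,\qquad x_2^{-1}azx_2,\ \ x_2^{-1}bx_2,\qquad x_3^{-1}ax_3,\ \ x_3^{-1}bzx_3.
\end{gathered}
$$
Then $\omega(G_1,X)$ is transcendental. There is also a closed orientable $3$-manifold whose fundamental group has transcendental growth rate for some finite generating set.
\end{theorem}

Being a right-angled Artin group, $G_1$ is biautomatic, CAT(0) and linear over $\Z$; see \cite{Cha}. It is also the group of a link in the $3$-sphere, namely a chain of three circles together with four split unknots. The growth rate in Theorem \ref{T1} is approximately $33.3$. It is determined by an equation involving a complete elliptic integral.

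With a slightly larger group, growth rates become much wilder.

\begin{theorem}\label{T2}
Let $G_2=(F_2\times F_2\times\Z)*F_3$.
\begin{enumerate}
\item[(i)] The numbers $\omega(G_2,X)$, where $X$ runs through the finite generating sets of $G_2$, generate a field of infinite transcendence degree over $\Q$.
\item[(ii)] No algorithm decides, given a finite generating set $X$ of $G_2$, whether $\omega(G_2,X)$ is algebraic. No algorithm decides whether $f_{G_2,X}$ is rational.
\end{enumerate}
\end{theorem}

Both theorems come from one construction, which makes the growth series of a free product depend on the way several subsets of one factor overlap.

\begin{definition}
Let $N$ be a group generated by a finite set $S$, and let $T\subset S$. An element $g$ of $N$ is \emph{tight} for $T$ if $|g|_T=|g|_S$. The set $T$ is \emph{admissible} if no $g$ satisfies $|g|_T=|g|_S+1$. For $E\subset N$ we put
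$$
P_E(t)=\sum_{g\in E}t^{|g|_S}.
$$
\end{definition}

\begin{theorem}\label{T3}
Let $N$ be an infinite group generated by a finite set $S$. Let $n\ge2$, let $T_1,\dots,T_n$ be admissible subsets of $S$, and let $E_i$ be the set of tight elements for $T_i$. Put
$$
D=P_{E_1}+\dots+P_{E_n}-P_{E_1\cup\dots\cup E_n}.
$$
Let $G$ be the free product of $N$ with the free group on $x_1,\dots,x_n,y$, and let
$$
X=S\cup\bigcup_{i=1}^n\bigl(x_i^{-1}T_ix_i\cup\{x_i,\ x_i^{-1}y\}\bigr).
$$
Then we have the identity of formal power series
\begin{equation}\label{main}
\frac1{f_{G,X}}=\frac1{P_N}+\frac{1-t}{1+t}\left(\sum_{i=1}^n\frac1{P_{E_i}}+\frac{(1-(n-1)t)^2}{1-t^2D}\right)-(n+1).
\end{equation}
The number $\rho=1/\omega(G,X)$ is at most $1/(2n+1)$, and $D$ converges at $\rho$. If $P_N,P_{E_1},\dots,P_{E_n}$ are rational functions, then $D(\rho)$ belongs to $\Q(\rho)$.
\end{theorem}

The series $D$ counts intersections of the sets $E_i$, and these can be complicated even when each $E_i$ is very simple. This use of inclusion--exclusion is familiar from Flajolet's work on ambiguous languages \cite{Fla}. In Theorem \ref{T1} one of the intersections is the commutator subgroup of $F_2$. In Theorem \ref{T2} the intersection is the solution set of a Post correspondence problem. Machines have been encoded in other counting problems on groups by Garrabrant and Pak \cite{GP}.

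Our method needs a free factor and redundant generators. It says nothing about the growth rates of $F_2\times F_2$ itself, nor about the infimum of $\omega(G,X)$ over all $X$.

\section{Word lengths in free products}

Let $N$ be a group and $I=\{0,1,\dots,k\}$. Let $\mathcal E$ be a finite set of triples $(i,g,j)$ in $I\times N\times I$. Define a graph $\Gamma$ with vertex set $N\times I$ by joining $(h,i)$ to $(hg,j)$ for all $h\in N$ and $(i,g,j)\in\mathcal E$. We assume that $\Gamma$ is connected, and we let $d(i,g,j)$ be the distance from $(1,i)$ to $(g,j)$. Since $N$ acts on $\Gamma$ by left translations,
\begin{equation}\label{tri}
d(i,gg',l)\le d(i,g,j)+d(j,g',l),\qquad d(j,g^{-1},i)=d(i,g,j).
\end{equation}

Let $G$ be the free product of $N$ with the free group on $x_1,\dots,x_k$. Put $x_0=1$ and
$$
[i,g,j]=x_i^{-1}gx_j,\qquad X=\{[i,g,j]:(i,g,j)\in\mathcal E\}.
$$
Call a sequence of triples $(i_1,g_1,j_1),\dots,(i_m,g_m,j_m)$, with $m\ge0$, \emph{reduced} if none of them has the form $(i,1,i)$ and if $j_l\ne i_{l+1}$ for $1\le l<m$. The first assertion below is the usual normal form in the universal group of a groupoid \cite{Hig}.

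\begin{lemma}\label{normal}
Every $\gamma\in G$ equals $[i_1,g_1,j_1]\cdots[i_m,g_m,j_m]$ for exactly one reduced sequence. The set $X$ generates $G$, and
$$
|\gamma|_X=\sum_{l=1}^m d(i_l,g_l,j_l).
$$
\end{lemma}

\begin{proof}
Every element of $G$ is a product of elements $[i,g,j]$. Such a product becomes reduced after finitely many applications of the rules
\begin{equation}\label{rules}
[i,g,j][j,g',l]=[i,gg',l],\qquad [i,1,i]=1.
\end{equation}

For uniqueness, consider the free product of $N$ with the free group on $y_0,\dots,y_k$. The homomorphism from $G$ to this group given by $g\mapsto y_0^{-1}gy_0$ and $x_j\mapsto y_0^{-1}y_j$ sends $[i,g,j]$ to $y_i^{-1}gy_j$. It therefore sends $\gamma$ to
$$
y_{i_1}^{-1}g_1y_{j_1}\,y_{i_2}^{-1}g_2y_{j_2}\cdots y_{i_m}^{-1}g_my_{j_m}.
$$
Omit the factors $g_l=1$. No cancellation is then possible, because $j_l\ne i_{l+1}$, and because $i_l\ne j_l$ when $g_l=1$. By the normal form theorem for free products, the sequence can be read off from the image of $\gamma$.

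A path in $\Gamma$ from $(1,i)$ to $(g,j)$ spells a word of the same length over $X\cup X^{-1}$ which represents $[i,g,j]$. So $X$ generates $G$, and $|\gamma|_X$ is at most the stated sum. Conversely, a word of length $M$ for $\gamma$ gives a sequence of $M$ triples, each with $d\le1$. By \eqref{tri}, the rules \eqref{rules} do not increase the sum of the values of $d$. Hence the stated sum is at most $M$.
\end{proof}

Let $\mathsf F$ be the matrix with entries
$$
\mathsf F_{ij}=\sum_{g\in N}t^{d(i,g,j)},\qquad i,j\in I.
$$
These lie in $\Z[[t]]$ because $\Gamma$ is locally finite. The matrix is symmetric by \eqref{tri}. It is invertible over $\Z[[t]]$, since it reduces to the identity at $t=0$. Let $\one$ be the column vector with all entries equal to $1$. The next lemma is a variant of the classical formula for the growth series of a free product, and of Leinster's formula for the magnitude of a one-point union of graphs \cite{Lei}.

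\begin{lemma}\label{weights}
If $\mathsf Fw=\one$, then $1/f_{G,X}=w_0+\dots+w_k-k$.
\end{lemma}

\begin{proof}
Write $f=f_{G,X}$. Let $h_i$ be the sum of $t^{|\gamma|_X}$ over the elements $\gamma\ne1$ whose reduced sequence has $i_1=i$. Then $f=1+\sum_ih_i$. Removing the first triple and using Lemma \ref{normal}, we get
$$
h_i=\sum_{j}(\mathsf F_{ij}-\delta_{ij})(f-h_j),
$$
that is, $\mathsf F(f\one-h)=f\one$. Thus $w=\one-h/f$, and the entries of $w$ add up to $k+1-(f-1)/f=k+1/f$.
\end{proof}

\section{Proof of Theorem \ref{T3}}

We apply Section 2 with $k=n+1$ and $x_k=y$. Let $\mathcal E$ consist of the triples $(0,g,0)$ with $g\in S$ and, for $1\le i\le n$, the triples
$$
(i,g,i)\ \text{ with } g\in T_i,\qquad (0,1,i),\qquad (i,1,k).
$$
The graph $\Gamma$ is connected, and the associated generating set is the set $X$ of the theorem. We abbreviate $|g|_S$ to $|g|$, and we put $E=E_1\cup\dots\cup E_n$.

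\begin{lemma}\label{dist}
Let $g\in N$, and let $i\ne j$ be in $\{1,\dots,n\}$. Then
$$
d(0,g,0)=|g|,\qquad d(0,g,i)=|g|+1,\qquad d(0,g,k)=d(i,g,j)=|g|+2,
$$
and
$$
d(i,g,i)=d(i,g,k)-1=\begin{cases}|g|&\text{if } g\in E_i,\\ |g|+2&\text{if } g\notin E_i.\end{cases}
$$
For $g\ne1$ we have
$$
d(k,g,k)=\begin{cases}|g|+2&\text{if } g\in E,\\ |g|+4&\text{if } g\notin E.\end{cases}
$$
\end{lemma}

\begin{proof}
Call the second coordinate of a vertex its level. An edge is \emph{vertical} if it changes the level, and \emph{horizontal} otherwise. A vertical edge keeps the first coordinate. A horizontal edge multiplies it by an element of $S\cup S^{-1}$. Every path under consideration therefore has at least $|g|$ horizontal edges. Its vertical edges describe a walk in the complete bipartite graph with parts $\{0,k\}$ and $\{1,\dots,n\}$. Conversely, a walk which visits level $0$ is realized by a path with exactly $|g|$ horizontal edges. This gives the first four values.

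There is no horizontal edge at level $k$. The least possible number of vertical edges is $0$ from level $i$ to level $i$, it is $1$ from $i$ to $k$, and it is $2$ from $k$ to $k$ when $g\ne1$. With that number of vertical edges, the least number of horizontal edges is $|g|_{T_i}$ in the first two cases and $\min_l|g|_{T_l}$ in the third. Any other path has at least two more vertical edges, and two more suffice to visit level $0$. Consequently
$$
d(i,g,i)=d(i,g,k)-1=\min\{|g|_{T_i},|g|+2\},\qquad d(k,g,k)=2+\min_{1\le l\le n}d(l,g,l).
$$
The result follows from the admissibility of the sets $T_i$.
\end{proof}

Write $P=P_N$ and $P_i=P_{E_i}$. Lemma \ref{dist} gives
$$
\mathsf F_{00}=P,\qquad \mathsf F_{0i}=tP,\qquad \mathsf F_{0k}=\mathsf F_{ij}=t^2P,
$$
$$
\mathsf F_{ii}=t^2P+(1-t^2)P_i,\qquad \mathsf F_{ik}=t\,\mathsf F_{ii},\qquad \mathsf F_{kk}=t^4P+(1-t^2)(1+t^2P_E).
$$
Let $\mathsf Fw=\one$. The row of index $0$ reads
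\begin{equation}\label{row0}
w_0+t(w_1+\dots+w_n)+t^2w_k=1/P.
\end{equation}
Subtract $t$ times row $0$ from row $i$, subtract $t^2$ times row $0$ from row $k$, and divide by $1-t^2$. We obtain
$$
P_i(w_i+tw_k)=\frac1{1+t},\qquad t\sum_{i=1}^nP_iw_i+(1+t^2P_E)w_k=1.
$$
Eliminating $w_1,\dots,w_n$ yields
$$
w_k=\frac{1-(n-1)t}{(1+t)(1-t^2D)}.
$$
Moreover, by \eqref{row0},
$$
w_0+\dots+w_k=\frac1P+(1-t)\sum_{i=1}^n(w_i+tw_k)+(1-t)\bigl(1-(n-1)t\bigr)w_k.
$$
Formula \eqref{main} now follows from Lemma \ref{weights}.

We turn to the assertions on $\rho$. In any infinite finitely generated group the sphere sizes satisfy $s_{m+m'}\le s_ms_{m'}$, so that $s_m\ge\omega^m$ by Fekete's lemma. Hence a growth series tends to infinity as $t$ increases to its radius of convergence.

Let $r\le1$ be the radius of convergence of $P$. The products $g_1x_1g_2x_1\cdots g_mx_1$, with $m\ge0$ and $g_l\in N$, are pairwise distinct, and their lengths are at most $\sum_l(|g_l|+1)$. Thus
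$$
f_{G,X}(t)\ge\sum_{m\ge0}\bigl(tP(t)\bigr)^m\qquad(0<t<r).
$$
The right-hand side diverges for $t$ close to $r$, so $\rho<r$. In particular $P$, the $P_i$ and $D$ converge and are continuous at $\rho$. Since $X$ contains the basis $x_1,\dots,x_n,x_1^{-1}y$ of a free group of rank $n+1$, we also have $\rho\le1/(2n+1)$.

Put
$$
R=n+1-\frac1P-\frac{1-t}{1+t}\sum_{i=1}^n\frac1{P_i}.
$$
On $[0,\rho)$ the series $f_{G,X}$, $P$ and $P_i$ converge and are at least $1$. So \eqref{main} shows that, on this interval,
$$
(1-t^2D)\Bigl(R+\frac1{f_{G,X}}\Bigr)=\frac{1-t}{1+t}\bigl(1-(n-1)t\bigr)^2.
$$
Letting $t$ increase to $\rho$, we find
\begin{equation}\label{rho}
\bigl(1-\rho^2D(\rho)\bigr)R(\rho)=\frac{1-\rho}{1+\rho}\bigl(1-(n-1)\rho\bigr)^2\ne0.
\end{equation}
If $P$ and the $P_i$ are rational, then they lie in $\Q(t)$, since their coefficients are integers. Then $R(\rho)$ is a non-zero element of $\Q(\rho)$, and \eqref{rho} gives $D(\rho)\in\Q(\rho)$. \qed

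\section{Proof of Theorem \ref{T1}}

We use the following theorem of Schneider \cite{Sch}: if an elliptic curve and a holomorphic differential on it are defined over the algebraic numbers, then the quotient by $\pi$ of any non-zero period of this differential is transcendental. For $0<\kappa<1$, put
$$
K(\kappa)=\int_0^1\frac{du}{\sqrt{(1-u^2)(1-\kappa^2u^2)}}=\frac\pi2\sum_{m\ge0}\binom{2m}{m}^2\Bigl(\frac\kappa4\Bigr)^{2m}.
$$
Since $4K(\kappa)$ is a period of $du/v$ on the curve $v^2=(1-u^2)(1-\kappa^2u^2)$, the number $K(\kappa)/\pi$ is transcendental whenever $\kappa$ is algebraic.

For $w$ in the free group on $a,b$, let $|w|$ be its reduced length, and let $\alpha(w)$ and $\beta(w)$ be the exponent sums of $a$ and of $b$. The next lemma is a case of Grigorchuk's cogrowth formula \cite{Gri}.

\begin{lemma}\label{cogrowth}
For $0<t<1/3$ we have
$$
\sum_{\alpha(w)=0}t^{|w|}=\sum_{\beta(w)=0}t^{|w|}=\frac{1-t^2}{\sqrt{(1-t)(1-3t)(1+3t^2)}},\qquad
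\sum_{\alpha(w)=\beta(w)}t^{|w|}=\sqrt{\frac{1-t^2}{1-9t^2}},
$$
and
$$
\sum_{\alpha(w)=\beta(w)=0}t^{|w|}=\frac{1-t^2}{1+3t^2}\cdot\frac2\pi\,K\Bigl(\frac{4t}{1+3t^2}\Bigr).
$$
\end{lemma}

\begin{proof}
In the group ring, let $\sigma_m$ be the sum of the elements of length $m$. Then $\sigma_1^2=\sigma_2+4$, and $\sigma_1\sigma_m=\sigma_{m+1}+3\sigma_{m-1}$ for $m\ge2$. Hence $(1-t\sigma_1+3t^2)\sum_m\sigma_mt^m=1-t^2$. For complex numbers $\xi,\eta$ of modulus one, we deduce that
$$
\sum_wt^{|w|}\xi^{\alpha(w)}\eta^{\beta(w)}=\frac{1-t^2}{1+3t^2-t(\xi+\xi^{-1}+\eta+\eta^{-1})}.
$$
The series converges absolutely, and $4t<1+3t^2$.

For $u>2v>0$, the mean of $1/(u-v(\xi+\xi^{-1}))$ over the unit circle is $(u^2-4v^2)^{-1/2}$. Taking $\eta=1$ and $\eta=\xi^{-1}$, and using the symmetry between $a$ and $b$, we get the first three sums. The last one is the mean over both $\xi$ and $\eta$. To compute it, expand the right-hand side as a geometric series. The constant term of $(\xi+\xi^{-1}+\eta+\eta^{-1})^l$ is $\binom{2m}m^2$ for $l=2m$, and it vanishes for odd $l$.
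\end{proof}

We prove a more general statement than Theorem \ref{T1}.

\begin{proposition}\label{P1}
Let $H$ be a group with a finite generating set $Y$ such that $f_{H,Y}$ is rational. Suppose that $Y$ contains two elements $a,b$ such that every reduced word in $a,b$ is geodesic with respect to $Y$. Then $(H\times\Z)*F_4$ has a finite generating set with transcendental growth rate.
\end{proposition}

\begin{proof}
Let $N=H\times\langle z\rangle$ and $S=\{z\}\cup Y\cup Yz\cup Yz^{-1}$. Then
$$
|hz^e|_S=\max\{|h|_Y,|e|\}\qquad(h\in H,\ e\in\Z).
$$
The ball of radius $m$ in $N$ is thus $2m+1$ times as large as the ball of radius $m$ in $H$. It follows that $P_N$ is rational.

We apply Theorem \ref{T3} with
$$
T_1=\{a,b\},\qquad T_2=\{az,b\},\qquad T_3=\{a,bz\}.
$$
The elements $a,b$ freely generate a subgroup of $H$. As $w$ runs through this subgroup, the elements $w$, $wz^{\alpha(w)}$ and $wz^{\beta(w)}$ run through the subgroups generated by $T_1$, $T_2$ and $T_3$, respectively. Each of these elements has length $|w|$, both for $S$ and for the corresponding $T_i$. So $T_i$ is admissible, $E_i$ is the subgroup which it generates, and $P_{E_i}=(1+t)/(1-3t)$.

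By inclusion--exclusion,
$$
D=P_{E_1\cap E_2}+P_{E_1\cap E_3}+P_{E_2\cap E_3}-P_{E_1\cap E_2\cap E_3}.
$$
These four series are the four sums of Lemma \ref{cogrowth}. Hence, for $0<t<1/3$,
\begin{equation}\label{D}
D(t)=\frac{2(1-t^2)}{\sqrt{(1-t)(1-3t)(1+3t^2)}}+\sqrt{\frac{1-t^2}{1-9t^2}}-\frac{1-t^2}{1+3t^2}\cdot\frac2\pi\,K\Bigl(\frac{4t}{1+3t^2}\Bigr).
\end{equation}

By Theorem \ref{T3}, the reciprocal $\rho$ of the growth rate satisfies $0<\rho\le1/7$ and $D(\rho)\in\Q(\rho)$. Suppose that $\rho$ is algebraic. Then $\kappa=4\rho/(1+3\rho^2)$ is an algebraic number in $(0,1)$, and \eqref{D} shows that $K(\kappa)/\pi$ is algebraic. This contradicts Schneider's theorem.
\end{proof}

For $H=F_2$ and $Y=\{a,b\}$, the generating set just constructed is the one listed in Theorem \ref{T1}. In this case
$$
P_N(t)=\frac{2(1-t)(1+3t)}{(1-3t)^2}-\frac{1+t}{1-t},
$$
so \eqref{main} and \eqref{D} give the growth series $1+38t+1260t^2+\cdots$ in closed form.

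Next, let $H=\langle a,a',b,b'\mid[a,a'][b,b']\rangle$ be the fundamental group of the closed orientable surface $\Sigma_2$ of genus two, and let $Y=\{a,a',b,b'\}$. Its growth series is rational \cite{Can}. Sending $a'$ and $b'$ to $1$ defines a homomorphism onto the free group on $a,b$ which does not increase lengths. So the reduced words in $a,b$ are geodesic, and Proposition \ref{P1} applies. The group $(H\times\Z)*F_4$ is the fundamental group of the connected sum of $\Sigma_2\times S^1$ with four copies of $S^2\times S^1$. \qed

\section{Proof of Theorem \ref{T2}}

Let $A$ and $B$ be finite alphabets, and let $\varphi,\psi:A^*\to B^*$ be morphisms of free monoids. A word $w$ over $A$ is a \emph{solution} if $\varphi(w)=\psi(w)$. A non-empty solution is \emph{primitive} if none of its non-empty proper prefixes is a solution. If $w$ and $ww'$ are solutions, then so is $w'$. Hence every solution is a product of primitive ones in exactly one way. Let $\Theta(t)$ be the sum of $t^{|w|}$ over the primitive solutions. The corresponding sum over all solutions is $1/(1-\Theta)$.

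\begin{lemma}\label{encode}
From $\varphi$ and $\psi$ one can compute a finite generating set $X$ of $G_2$ with the following properties. The series $\Theta$ converges at $\rho=1/\omega(G_2,X)$, we have $0<\rho<1$, and $\Theta(\rho)\in\Q(\rho)$. If $\Theta$ is a polynomial, then $f_{G_2,X}$ is rational.
\end{lemma}

\begin{proof}
Sending the $i$-th letter to $a^ib$ embeds a finitely generated free monoid in $F_2$. Let $c:A^*\to F_2$ be this embedding, and regard $\varphi$ and $\psi$ as taking values in $F_2$ in the same way. Choose a positive integer $L$ such that the images of all letters under $c$, $\varphi$ and $\psi$ have length at most $L/3$. In $N=F_2\times F_2\times\Z$, put
$$
S=\{(u,v,1):|u|,|v|\le L\},
$$
$$
T_1=\{(c(p),\varphi(p),1):p\in A\},\qquad T_2=\{(c(p),\psi(p),1):p\in A\}.
$$

The products of exactly $m$ elements of $S\cup S^{-1}$ are the triples $(u,v,e)$ with
\begin{equation}\label{ball}
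|u|,|v|\le Lm,\qquad |e|\le m,\qquad e\equiv m\pmod 2.
\end{equation}
These are also the elements whose length is at most $m$ and has the parity of $m$. So $S$ generates $N$, and
$$
P_N=(1-t^2)\sum_{m\ge0}(m+1)(2\cdot3^{Lm}-1)^2t^m
$$
is rational. Every word for $(u,v,e)$ has length congruent to $e$ modulo $2$, so $T_1$ and $T_2$ are admissible.

Let $M_i$ be the monoid generated by $T_i$. It is free on $T_i$, because $c$ is injective. The third coordinate shows that the elements of $M_i\cup M_i^{-1}$ are tight. Now consider a word of length $m\ge3$ over $T_i\cup T_i^{-1}$ which uses both $T_i$ and $T_i^{-1}$. Since $m/3\le m-2$, the element it represents satisfies \eqref{ball} with $m-2$ in place of $m$. So this word is not a shortest word for a tight element. It follows that $E_i$ is the union of $M_i$, of $M_i^{-1}$, and of a finite set of elements with third coordinate $0$.

Thus $P_{E_i}$ differs from $2/(1-|A|t)$ by a polynomial. By the injectivity of $c$, the elements of $M_1\cap M_2$ correspond to the solutions, with the same lengths. Therefore
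$$
D=P_{E_1\cap E_2}\in\frac2{1-\Theta}+\Z[t].
$$
All the assertions now follow from Theorem \ref{T3} with $n=2$.
\end{proof}

We next recall Post's reduction \cite{Post}, in the textbook form of \cite{HU}. We include the proof because we need to count the solutions.

\begin{lemma}\label{post}
From a non-deterministic Turing machine one can compute morphisms $\varphi,\psi$ whose primitive solutions are in bijection with the accepting computations on the empty input. A computation with $m$ steps corresponds to a solution of length at least $m$.
\end{lemma}

\begin{proof}
As usual, write a configuration as a word with end markers in which a single letter, the state, marks the position of the head. Let an accepting configuration be erased, in a fixed order, down to one fixed word. We obtain a finite set of rules $(u,v)$, an initial word $C$ and a final word $C'$, where each of $u,v,C,C'$ contains exactly one state. A \emph{derivation} is a sequence of applications of rules, each replacing a factor $u$ by $v$, which leads from $C$ to $C'$. Accepting computations correspond bijectively to derivations, and the latter have at least as many steps.

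Take new letters $\#$, $\star$, $\vdash$ and $\dashv$. Let $\lambda(w)$ and $\mu(w)$ be obtained from $w$ by inserting $\star$ before, respectively after, each letter, so that $\lambda(w){\star}={\star}\mu(w)$. Call $(u,v)$ a \emph{pair} if it is a rule, or if $u=v$ is either $\#$ or a letter of the original alphabet which is not a state. The alphabet $A$ consists of a start letter, an end letter, and one letter for each pair. Their images are as follows:
$$
\begin{array}{c|c|c|c}
&\text{start}&(u,v)&\text{end}\\ \hline
\varphi&{\vdash}&\lambda(u)&\lambda(C'\#){\star}{\dashv}\\
\psi&{\vdash}{\star}\mu(C\#)&\mu(v)&{\dashv}
\end{array}
$$

Comparing first and last letters, we see that a non-empty solution $w$ begins with the start letter and finishes with the end letter. The first occurrence of $\dashv$ shows that the prefix of $w$ up to its first end letter is a solution. So $w$ is primitive exactly when it contains only one end letter. In that case it contains only one start letter, since a second one would put in $\psi(w)$ the factor ${\star}{\vdash}$, which cannot occur in $\varphi(w)$. Consequently the primitive solutions correspond to the sequences of pairs $(u_1,v_1),\dots,(u_q,v_q)$ with
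\begin{equation}\label{pcp}
u_1\cdots u_q\,C'\#=C\#\,v_1\cdots v_q.
\end{equation}

Cut a sequence of pairs into rows at the pairs $(\#,\#)$, of which there are $m$, say. Let $U_l$ and $V_l$ be the products of the first and of the second components in the $l$-th row, for $1\le l\le m+1$. Then \eqref{pcp} holds if and only if the last row is empty and
$$
(U_1,\dots,U_m,C')=(C,V_1,\dots,V_m).
$$
By induction, each of $U_1,\dots,U_m$ then contains exactly one state. So each of the first $m$ rows applies exactly one rule and copies the other letters. Such sequences are in bijection with the derivations with $m$ steps.
\end{proof}

The last ingredient is a Liouville-type argument. Recall that a real number is \emph{computable} if some algorithm approximates it by rationals to any prescribed accuracy.

\begin{lemma}\label{liouville}
Let $s\ge0$, and let $\xi_1,\dots,\xi_s$ be algebraically independent computable real numbers. There is a computable increasing function $\Phi$ on the positive integers with the following property. Let $\Theta(t)=\sum_{j\ge1}t^{\ell_j}$, with integers $\ell_j\ge\Phi(j)$, and let $\rho\in(0,1)$ satisfy $\Theta(\rho)\in\Q(\rho)$. Then $\rho$ is transcendental over $\Q(\xi_1,\dots,\xi_s)$. If the sequence of coefficients of $\Theta$ is computable, then so is $\rho$.
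\end{lemma}

\begin{proof}
Write $\xi=(\xi_1,\dots,\xi_s)$, and let $Z=(Z_1,\dots,Z_s)$ be indeterminates. For a non-zero $V\in\Z[Z]$, the number $V(\xi)$ is non-zero, so a positive lower bound for its modulus can be computed. Hence there is a computable increasing integer function $\Lambda$, with $\Lambda(m)>m$, such that
\begin{equation}\label{lower}
|V(\xi)|\ge2^{-\Lambda(m)}
\end{equation}
for all non-zero $V$ of degree at most $m^2$ with coefficients of modulus at most $2^{m^2}$. Put $\Psi(m)=m\Lambda(m)$, and let $\Phi(j)=\Psi^{j}(j)$, where $\Psi^j$ is the $j$-th iterate of $\Psi$.

Let $\Theta$ and $\rho$ be as in the statement. Since $\Phi$ increases, we may rearrange the $\ell_j$ in non-decreasing order and keep the inequalities $\ell_j\ge\Phi(j)\ge j$. We claim that
\begin{equation}\label{gap}
\ell_{j+1}>\Psi(\ell_j)\quad\text{for infinitely many } j.
\end{equation}
Otherwise there is $j_0$ with $\ell_j\le\Psi^{j-j_0}(\ell_{j_0})$ for all $j\ge j_0$, and this is less than $\Phi(j)$ when $j$ is large.

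Write $\Theta(\rho)=Q_0(\rho)/Q_1(\rho)$, with $Q_0,Q_1\in\Z[t]$ and $Q_1(\rho)\ne0$. Take a large $j$ as in \eqref{gap}, put $m=\ell_j$, and set
$$
Q(t)=Q_0(t)-Q_1(t)\sum_{i\le j}t^{\ell_i}.
$$
In what follows, the implied constants do not depend on $j$. The degree of $Q$ and the sum of the moduli of its coefficients are $O(m)$. Since $Q(\rho)=Q_1(\rho)\sum_{i>j}\rho^{\ell_i}$, and since $\sum_i\rho^{\ell_i/2}$ converges, we have
$$
0<|Q(\rho)|=O\bigl(\rho^{\Psi(m)/2}\bigr).
$$

Suppose that $W(\xi,\rho)=0$ for some $W\in\Z[Z,t]$ which is irreducible over $\Q(Z)$. Let $V\in\Z[Z]$ be the resultant of $W$ and $Q$ with respect to $t$. It is non-zero, because $Q(\rho)\ne0$. Its degree is $O(m)$ and its coefficients are at most $e^{O(m)}$ in modulus. So \eqref{lower} applies. On the other hand, expressing $V(\xi)$ through the values of $Q$ at the roots of $W(\xi,t)$, one of which is $\rho$, we get
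$$
|V(\xi)|\le e^{O(m)}\rho^{m\Lambda(m)/2}.
$$
For large $m$ this contradicts \eqref{lower}. The first assertion follows.

For the second one, note that $Q_0-Q_1\Theta$ is analytic in the unit disc. It is not identically zero, since otherwise the first assertion would apply to a rational number. Hence $\rho$ is a simple zero of this function or of one of its derivatives. The coefficient of $t^m$ in $\Theta$ is at most $m$, so all these functions can be evaluated to any accuracy at rational points of $(0,1)$. Starting from a small rational interval around $\rho$, we can therefore compute $\rho$ by locating a change of sign.
\end{proof}

We now prove assertion (i) of Theorem \ref{T2}. Suppose that $\xi_1,\dots,\xi_s$, with $s\ge0$, are algebraically independent computable numbers, each of which is the reciprocal of a growth rate of $G_2$. Let $\Phi$ be given by Lemma \ref{liouville}. Consider a machine which first guesses a positive integer $j$, in exactly one way, then writes $\Phi(j)$ in unary by a deterministic computation, and accepts. It has one accepting computation for each $j$, with at least $\Phi(j)$ steps.

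Lemma \ref{post} gives morphisms for which $\Theta=\sum_{j\ge1}t^{\ell_j}$ with $\ell_j\ge\Phi(j)$. The coefficients of $\Theta$ can be computed by testing all words of a given length. By Lemmas \ref{encode} and \ref{liouville}, there is a generating set $X$ such that $\xi_{s+1}=1/\omega(G_2,X)$ is computable and transcendental over $\Q(\xi_1,\dots,\xi_s)$. Assertion (i) follows by induction.

For (ii), let $\Phi$ be the function of Lemma \ref{liouville} for $s=0$. Given a deterministic Turing machine $\mathcal M$, modify the machine above as follows. After guessing $j$, it simulates $j$ steps of $\mathcal M$ on the empty input, and it rejects if $\mathcal M$ has halted. Otherwise it writes $\Phi(j)$ and accepts. Let $X$ be the generating set obtained from Lemmas \ref{post} and \ref{encode}. It can be computed from $\mathcal M$, as a list of words in the standard generators of $G_2$.

If $\mathcal M$ halts, then $\Theta$ is a polynomial, so $f_{G_2,X}$ is rational and $\omega(G_2,X)$ is algebraic. If $\mathcal M$ does not halt, then $\omega(G_2,X)$ is transcendental by Lemma \ref{liouville}, so $f_{G_2,X}$ is not rational. An algorithm for either question would therefore solve the halting problem. \qed

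\end{document}
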